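\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\newcommand\Gm{\mathbf G_m}
\newcommand\cA{\mathcal A}
\newcommand\cU{\mathcal U}
\newcommand\cG{\mathcal G}
\newcommand\cO{\mathcal O}
\newcommand\fm{\mathfrak m}
\newcommand\tU{\widetilde U}
\DeclareMathOperator\Per{Per}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\title{$p$-adic nowhere density of Hecke orbits for degenerating abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a proper closed subvariety of the Siegel moduli space $\cA_g$ over $\mathbf C_p$. A folklore conjecture predicts that the Hecke orbit of $Z$ is nowhere dense in the $p$-adic topology. We prove this on the locus of abelian varieties whose semi-abelian reduction has ordinary abelian part, for any toric rank, and in particular on the totally degenerate locus. Isogenies of every degree are allowed. For the prime-to-$p$ Hecke orbit we prove nowhere density in all of $\cA_g(\mathbf C_p)$. There is no restriction on $p$, on $g$ or on the dimension of $Z$.
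\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $C=\mathbf C_p$. Let $\cA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $C$, and put $d=\dim\cA_g=g(g+1)/2$. Over the complex numbers, the Hecke orbit of a single point is dense. The $p$-adic picture is expected to be the opposite. A folklore conjecture, recorded in the introduction of \cite{Fu1}, says that the Hecke orbit of a lower-dimensional subvariety of a Shimura variety is nowhere dense in the set of $C$-points. The orbit is a countable union of proper subvarieties, so it is meagre. The problem is to control its closure.

\subsection{}
Maulik and Poonen \cite{MP} proved that the locus where the Picard number jumps in a family with good reduction is nowhere dense. Fu \cite{Fu2} proved the conjecture for the projective unitary Shimura varieties which are globally uniformized by Drinfeld spaces. That proof uses the properness of the action of the $p$-adic group. The examples in \cite{Fu1} show that, without compactness and finiteness hypotheses, the orbit of a $p$-adic analytic curve can be dense.

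We know of no earlier result for a general $Z\subset\cA_g$ at points of bad reduction. Compactness fails there for two reasons. First, isogenies of $p$-power degree expand different directions by unbounded and unrelated factors. Second, even isogenies of degree prime to $p$ move the valuations of the periods through a non-discrete set of rational quadratic forms. In a Fourier expansion, the second effect can cancel the first.

\subsection{Overview of results}
An abelian variety over $C$ has semi-abelian reduction. Let $\cU\subset\cA_g(C)$ be the open set where the abelian quotient of the reduction is ordinary. The quotient may be zero, so $\cU$ contains every totally degenerate abelian variety.

\begin{thm}\label{thm:main}
Let $Z\subsetneq\cA_g$ be a closed subvariety. The set of points of $\cU$ which are isogenous to a point of $Z(C)$ is nowhere dense. The isogenies need not respect the polarizations.
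\end{thm}

For $g\geq4$, take $Z$ to be the closure of the Torelli locus. Then a dense open subset of $\cU$ consists of abelian varieties isogenous to no Jacobian. This subset contains points over $\overline\Q$. We thus obtain a local proof of the existence theorem of Chai--Oort and Tsimerman \cite{CO,Ts}; see also \cite{MZ}.

\subsection{}
Theorem~\ref{thm:main} follows from a statement about a much coarser relation than isogeny. In \S\ref{sec:ST} we attach to $A\in\cU$ a $\Q_p$-subspace $\Per(A)\subset C$ of dimension at most $d$, which depends only on the isogeny class of $A$. If $A$ is totally degenerate with period matrix $(q_{ij})$, then $\Per(A)$ is spanned by the $\log q_{ij}$, where $\log p=0$.

\begin{thm}\label{thm:periods}
Let $Z\subset\cA_g$ be a closed subvariety, and let $\dim Z<r\leq d$. The set of $s\in C^r$ whose coordinates span $\Per(A)$ for some $A\in Z(C)\cap\cU$ is nowhere dense in $C^r$.
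\end{thm}

Away from $p$, we need no hypothesis on the reduction.

\begin{thm}\label{thm:primetop}
Let $Z\subsetneq\cA_g$ be a closed subvariety. The prime-to-$p$ Hecke orbit of $Z(C)$ is nowhere dense in $\cA_g(C)$.
\end{thm}

\subsection{}
We outline the proof of Theorem~\ref{thm:periods}. Pulling back an equation of $Z$ along a sequence of isogenies gives a sequence of functions on a fixed perfectoid polydisc. We must find points at which their zeros do not accumulate. In \S\ref{sec:limits} we sort the coordinates according to the rate at which the sequence expands them. In \S\ref{sec:test} we construct test points with many Galois conjugates over a field containing all roots of unity and all roots of $p$. In \S\S\ref{sec:series}--\ref{sec:nonvanishing} we add the coordinates one rate at a time. At each step a rescaled limit of our functions is a nonzero power series. If it vanished at the test point, it would be too small at the conjugates of that point. The geometry enters in \S\S\ref{sec:ST}--\ref{sec:primetop}.

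Several of the tools have been used in related settings. Ultraproducts and Galois actions appear in Scanlon's work on the Tate--Voloch conjecture \cite{Sca}. Tilting was applied to problems of that kind by Xie \cite{Xi} and Qiu \cite{Qi}. Controlling a family of power series by finitely many coefficients is a device of Denef and van den Dries \cite{DD}. We also use the principle that a power series whose initial form is a monomial cannot vanish, as in \cite[\S8]{Ra}.

\begin{rem}
We do not prove the whole conjecture for $\cA_g$. Our methods do not cover isogenies of unbounded $p$-power degree outside $\cU$, where they no longer act linearly on a formal torus.
\end{rem}

\subsection{General notation}
Let $\cO$, $\fm$ and $k$ be the valuation ring, maximal ideal and residue field of $C$, and put $W=W(k)\subset\cO$. Valuations are written $v$, with $v(p)=1$. The valuation of a vector is the least valuation of its coordinates.

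Fix a homomorphism $\Q\to C^\times$, $\tau\mapsto p^\tau$, sending $1$ to $p$. Let $F_0=\Q_p(\mu_\infty,p^\Q)$, let $F$ be its closure in $C$, and let $\Gamma=\Gal(\overline\Q_p/F_0)$. Then $W\subset F$, and $\Gamma$ acts continuously on $C$ by isometries fixing $F$. The group $\Gal(F_0/\Q_p)$ is metabelian, whereas $\Gal(\overline\Q_p/\Q_p)$ is torsion-free and not metabelian. Hence $\Gamma$ is infinite, and each of its open subgroups is nontrivial.

\section{Generalities concerning tilts and limits}\label{sec:limits}

\subsection{}\label{par:tilt}
Let $C^\flat$ be the tilt of $C$ \cite[\S3]{Sch}, with valuation ring $\cO^\flat$ and maximal ideal $\fm^\flat$. The map $x\mapsto x^\sharp$ from $C^\flat$ to $C$ is continuous, multiplicative, surjective and $\Gamma$-equivariant, and it preserves valuations. It induces a ring isomorphism $\cO^\flat/p^\flat\cong\cO/p$. Here $p^\flat=(p,p^{1/p},\dots)$, which is fixed by $\Gamma$.

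Put $U=1+\fm$ and $\tU=1+\fm^\flat$. The multiplicative group $\tU$ is a topological $\Q_p$-vector space, and
\[ \ell:\tU\to C,\qquad \ell(\xi)=\log(\xi^\sharp) \]
is continuous, $\Q_p$-linear and surjective. It is also open. Indeed, suppose $v(s)\geq N+2$ and choose $\eta$ with $\eta^\sharp=\exp(p^{-N}s)$. Then $v(\eta-1)\geq1$, so $\ell(\eta^{p^N})=s$ and $v(\eta^{p^N}-1)\geq p^N$.

For $\xi\in\tU^r$ and a row vector $\rho\in\Q_p^r$, write $\xi^\rho=\prod\xi_i^{\rho_i}$. For a matrix $\gamma$ with $r$ columns, define $\xi^\gamma$ row by row. Since $C^\flat$ has characteristic $p$,
\begin{equation}\label{eq:scale}
v(\xi^\rho-\eta^\rho)\geq p^{-N}v(\xi-\eta)\qquad(\rho\in p^{-N}\Z_p^r).
\end{equation}

\subsection{}\label{par:limits}
Fix a non-principal ultrafilter on the positive integers. The phrase ``for almost all $n$'' and all limits in $n$ refer to it. For a valued field $K$, let $K^*$ be the ring of bounded sequences in $K$ modulo those tending to zero. This is a complete valued field containing $K$. We write $\lim a_n$ for the class of $(a_n)$, and $K^{*\circ}$ for the valuation ring.

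Suppose that $N_n$ are integers tending to $\infty$, and put $\delta_n=p^{-N_n}$. For $a_n\in\cO$, choose $a_n'\in\cO^\flat$ lifting $a_n\bmod p$, and set
\[ [a_n]_\delta=\lim\,(a_n')^{p^{N_n}}\in(C^\flat)^{*\circ}. \]
This does not depend on the lifts. It defines a ring homomorphism on sequences, and
\begin{equation}\label{eq:vlimit}
v([a_n]_\delta)=\lim v(a_n)/\delta_n\in[0,\infty].
\end{equation}

\begin{lem}\label{lem:rows}
Let $\gamma_n$ be a sequence of $d\times r$ matrices over $\Q_p$. There are a matrix $P\in\GL_d(\Z_p)$, a partition $\{1,\dots,d\}=I_0\sqcup\dots\sqcup I_e$ with $I_0$ possibly empty, and integers $N_{j,n}$ with $N_{0,n}=0$, with the following properties. Write $\rho_{i,n}$ for the rows of $P\gamma_n$.
\begin{enumerate}
\item[(i)] We have $N_{j,n}-N_{j-1,n}\to\infty$ for $1\leq j\leq e$.
\item[(ii)] There is an integer $N\geq0$ such that $\rho_{i,n}\in p^{-N}\Z_p^r$ for $i\in I_0$ and almost all $n$.
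\item[(iii)] For $j\geq1$ and $i\in I_j$, the vectors $p^{N_{j,n}}\rho_{i,n}$ lie in $\Z_p^r$ for almost all $n$. Their limits $\lambda_i$, for $i\in I_j$, are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the module of row vectors $V=\Z_p^d$. If the sets $V\gamma_n$ have a common bound for almost all $n$, stop. Otherwise let $N_n$ be the least integer with $p^{N_n}V\gamma_n\subset\Z_p^r$. Then $N_n\to\infty$. By compactness, the maps $p^{N_n}\gamma_n:V\to\Z_p^r$ converge to a nonzero map. Its kernel $V'$ is a direct summand of smaller rank, on which $p^{N_n}\gamma_n\to0$. Repeat with $V'$ in place of $V$.

This gives a finite flag of direct summands. Let the rows of $P$ be a basis adapted to the flag, and number the steps starting from the last.
\end{proof}

The lemma says nothing about relations between vectors $\lambda_i$ from different blocks, and such relations do occur.

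\section{Test points}\label{sec:test}

\subsection{}
In \S\S\ref{sec:test}--\ref{sec:nonvanishing} we fix an integer $r\geq1$ and elements $c_1,\dots,c_m\in C$. These will be the coefficients of the equations of $Z$. We also fix positive real numbers $\alpha_1,\dots,\alpha_r$ which are linearly independent over $\Q$.

\begin{defn}
Let $K=C$ or $C^\flat$. A point $x\in K^r$ is \emph{mobile} if there are $\sigma_j\in\Gamma$ with $\sigma_j\to1$, and real numbers $M_j\to\infty$, such that for all $i$ and $l$
\[ v(\sigma_jx_i-x_i)/M_j\to\alpha_i,\qquad v(\sigma_jc_l-c_l)/M_j\to\infty . \]
A \emph{test point} is a point $x\in\tU^r$ such that both $x$ and $\ell(x)\in C^r$ are mobile.
\end{defn}

\begin{lem}\label{lem:dense}
The mobile points contain a dense $G_\delta$ subset of $K^r$. The test points are dense in $\tU^r$.
\end{lem}

\begin{proof}
Let $\Gamma_j$ be a decreasing basis of open subgroups of $\Gamma$. Let $\Omega_j$ be the set of $x\in K^r$ for which there are $M\geq j$ and $\sigma\in\Gamma_j$ such that, for all $i$ and $l$,
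\[ |v(\sigma x_i-x_i)-\alpha_iM|<1,\qquad v(\sigma c_l-c_l)\geq M^2 . \]
This set is open, and every point of $\bigcap\Omega_j$ is mobile. We show that $\Omega_j$ is dense.

Let $x^0\in K^r$ and $M\geq j$. Choose $\sigma\in\Gamma_j$, $\sigma\neq1$, so close to $1$ that
\[ v(\sigma c_l-c_l)\geq M^2,\qquad v(\sigma x_i^0-x_i^0)>\alpha_iM+1 . \]
Some element of $\cO^\flat$ is moved by $\sigma$. A sufficiently high $p$-power root $z$ of that element satisfies $v(\sigma z-z)<1$, and then so does $z^\sharp$. Put
\[ x_i=x_i^0+(p^\flat)^{\lfloor\alpha_iM\rfloor}z\quad\text{if }K=C^\flat,\qquad
x_i=x_i^0+p^{\lfloor\alpha_iM\rfloor}z^\sharp\quad\text{if }K=C. \]
Then $x\in\Omega_j$, and $x$ is close to $x^0$ when $M$ is large.

The first assertion now follows from Baire's theorem. So does the second, because $\ell$ is continuous and open.
\end{proof}

\begin{lem}\label{lem:dominant}
Let $x\in K^r$ be mobile, with $v(x)>0$ and with $\sigma_j,M_j$ as above. Let $G$ be a nonzero power series in $r$ variables over $K^{*\circ}$. Then $v(G(\sigma_jx))/M_j$ has a finite limit. In particular $G(\sigma_jx)\neq0$ for large $j$.
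\end{lem}

\begin{proof}
Write $G(x+\Delta)=\sum G_\nu\Delta^\nu$. The $G_\nu$ are integral and not all zero. There is a unique $\nu_0$ in the support which minimizes $\langle\alpha,\nu\rangle$. Since $\langle\alpha,\nu\rangle$ grows linearly with $|\nu|$, there is an $\epsilon>0$ such that
\[ \langle\alpha',\nu\rangle\geq\langle\alpha',\nu_0\rangle+\epsilon \]
for all other $\nu$ in the support and all $\alpha'$ near $\alpha$.

Take $\Delta=\sigma_jx-x$ and $\alpha_i'=v(\Delta_i)/M_j$. For large $j$ we have $\epsilon M_j>v(G_{\nu_0})$, so the term indexed by $\nu_0$ has strictly smaller valuation than every other term. The limit is therefore $\langle\alpha,\nu_0\rangle$.
\end{proof}

\section{Power series with Witt vector coefficients}\label{sec:series}

\subsection{}
Let $D$ be a perfect integral domain of characteristic $p$. A sequence of homomorphisms $y_n:D\to k$ is \emph{generic} if every nonzero $h\in D$ satisfies $y_n(h)\neq0$ for almost all $n$. Given a power series $b$ over $W(D)$, a homomorphism $y:D\to k$ and a tuple $z$ of elements of $\fm$, we write $b(y;z)\in\cO$ for the result of applying $W(y)$ to the coefficients and evaluating at $z$.

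The ring $W(D)$ need not be noetherian. The next lemma is a substitute.

\begin{lem}\label{lem:finite}
Let $X$ be a finite set of variables, and let $(b_\nu)$ be any family in $W(D)[[X]]^m$. There are a finite subfamily and a nonzero $h\in D$ such that every $b_\nu$ is a linear combination of the subfamily with coefficients in $W(D[1/h])[[X]]$.
\end{lem}

\begin{proof}
We may assume $m=1$. For general $m$, regard vectors as linear forms in $m$ new variables, and take the linear part of the resulting identities.

Let $K$ be the fraction field of $D$, and put $R_K=W(K)[[X]]$ and $R_h=W(D[1/h])[[X]]$. These rings are $(p,X)$-adically complete. Their associated graded rings are the polynomial rings over $K$ and $D[1/h]$ in $X$ and the class of $p$. Define the \emph{leading term} of a nonzero element to be the lexicographically first term of its initial form.

Since $R_K$ is noetherian, a finite subfamily generates the ideal $I=\sum b_\nu R_K$. By Dickson's lemma there are $b_1',\dots,b_t'\in I$ such that the leading monomial of any nonzero element of $I$ is divisible by that of some $b_i'$. Write each $b_i'$ as a combination of the subfamily. Truncating the coefficients modulo a high power of $(p,X)$ does not change the leading term of $b_i'$. So we may assume that these coefficients lie in one ring $R_h$, and that the leading coefficients of the $b_i'$ are units of $D[1/h]$.

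Given a nonzero element of $I\cap R_h$, we can now cancel its leading term by subtracting a multiple of some $b_i'$. The multiplier is a Teichm\"uller representative from $D[1/h]$ times a monomial in $p$ and $X$. The remainder again lies in $I\cap R_h$. There are finitely many monomials of each degree, so repeating this step gives a convergent expression in $\sum R_hb_i'$.
\end{proof}

\subsection{}\label{par:bn}
Let $F'$ be generated over $F$ by finitely many elements of $\overline\Q_p$, and let $\Gamma'\subset\Gamma$ be an open subgroup fixing $F'$. Let $y_n$ be a generic sequence. Let $w_n$ be tuples of elements of $\fm\cap F'$, to be substituted for the variables $X$. For $b=(b_1,\dots,b_m)\in W(D)[[X,S_1,\dots,S_r]]^m$ put
\[ b_n(\sigma,S)=\sum_{l=1}^m\sigma(c_l)\,b_l(y_n;w_n,S)\qquad(\sigma\in\Gamma',\ S\in\fm^r). \]
From now on a subscript $n$ always refers to the sequence and a subscript $l$ to a component. Note that $b_n(\sigma,\sigma S)=\sigma(b_n(1,S))$.

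\begin{prop}\label{prop:charzero}
Let $S^0\in\fm^r$ be mobile. One of the following holds.
\begin{enumerate}
\item[(i)] For almost all $n$, the function $b_n$ vanishes on $\Gamma'\times\fm^r$.
\item[(ii)] There is a neighbourhood $\Omega$ of $(1,S^0)$ such that, for almost all $n$, we have $b_n(1,S^0)\neq0$ and
\[ v\bigl(b_n(\sigma,S)-b_n(1,S^0)\bigr)\geq v\bigl(b_n(1,S^0)\bigr)+1\qquad\text{on }\Omega. \]
\end{enumerate}
\end{prop}

\begin{proof}
Write $b_n(1,S)=\sum_\nu a_{\nu,n}S^\nu$, so that $b_n(\sigma,S)=\sum_\nu\sigma(a_{\nu,n})S^\nu$. Suppose that (i) fails. Apply Lemma~\ref{lem:finite} to the coefficients of $b$ as a series in $S$. It shows that for almost all $n$ the minimum of the $v(a_{\nu,n})$ is attained in a fixed finite set of indices. Hence there is one index $\nu_0$ such that, for almost all $n$, the coefficient $a_n=a_{\nu_0,n}$ is nonzero and has least valuation. Put
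\[ G=\sum_\nu\lim(a_{\nu,n}/a_n)\,S^\nu\in C^{*\circ}[[S]]. \]
Then $G\neq0$, and $G(S)=\lim b_n(1,S)/a_n$ for every $S\in\fm^r$.

The $a_{\nu,n}$ lie in the finite-dimensional $F'$-space $\sum F'c_l$. Since $F'$ is complete, all norms on this space are equivalent. So there is a constant $\kappa_0$ such that
\[ v(\sigma a-a)\geq v(a)+\theta(\sigma),\qquad\text{where }\theta(\sigma)=\min_lv(\sigma c_l-c_l)-\kappa_0, \]
for all $a$ in this space and all $\sigma\in\Gamma'$. Therefore
\begin{equation}\label{eq:theta}
v\bigl(b_n(\sigma,S)-b_n(1,S)\bigr)\geq v(a_n)+\theta(\sigma).
\end{equation}

Suppose that $G(S^0)=0$. Since $\sigma$ is an isometry, $b_n(\sigma,\sigma S^0)/a_n\to0$. Then \eqref{eq:theta} gives $v(G(\sigma S^0))\geq\theta(\sigma)$ for all $\sigma\in\Gamma'$. But $\theta(\sigma_j)/M_j\to\infty$, which contradicts Lemma~\ref{lem:dominant}.

Hence there is a constant $\kappa$ with $v(b_n(1,S^0))\leq v(a_n)+\kappa$ for almost all $n$. Assertion (ii) holds on the set where $\theta(\sigma)\geq\kappa+1$ and $v(S-S^0)\geq\kappa+1$.
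\end{proof}

\section{The non-vanishing theorem}\label{sec:nonvanishing}

\subsection{}\label{par:data}
In this section we allow an unbounded sequence of linear substitutions. We fix the following data:
\begin{enumerate}
\item[(i)] a perfect domain $D$ and a generic sequence $y_n:D\to k$;
\item[(ii)] series $f_1,\dots,f_m\in W(D)[[X,T_1,\dots,T_d]]$;
\item[(iii)] tuples $w_n$ of elements of $\fm\cap F$, to be substituted for $X$;
\item[(iv)] matrices $\gamma_n$ of size $d\times r$ over $\Q_p$.
\end{enumerate}
Define $\varphi_n:\tU^r\to C$ by
\[ \varphi_n(\xi)=\sum_{l=1}^mc_l\,f_l\bigl(y_n;w_n,(\xi^{\gamma_n})^\sharp-1\bigr). \]

\begin{thm}\label{thm:nonvanishing}
Every test point $x$ has a neighbourhood $B$ with the following property. Either $\varphi_n$ vanishes identically on $B$ for almost all $n$, or $\varphi_n$ has no zero on $B$ for almost all $n$.
\end{thm}

The proof occupies the rest of this section.

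\subsection{}
Apply Lemma~\ref{lem:rows}. The matrix $P$ acts on the series $f_l$ by an automorphism of the formal torus with coordinates $1+T_i$, so we may assume $P=1$. Put $\delta_{j,n}=p^{-N_{j,n}}$. Then $\delta_{0,n}=1$ and $\delta_{j-1,n}/\delta_{j,n}\to\infty$.

We first rewrite the variables indexed by $I_0$. Let $N$ be as in Lemma~\ref{lem:rows}(ii). Choose a ball $H\subset\tU^r$ around $1$ so small that, for $\eta\in H$ and $\rho\in p^{-N}\Z_p^r$,
\[ v(\ell(\eta))\geq N+4,\qquad(\eta^\rho)^\sharp=\exp(\rho\cdot\ell(\eta)). \]
Put $B_0=xH$. Since $\ell$ is open, there is an $x^0\in B_0$ with $\ell(x^0)\in\overline\Q_p^{\,r}$. An element of $U$ whose logarithm is algebraic over $\Q_p$ is itself algebraic. Let $F'$ be generated over $F$ by the coordinates of $\ell(x^0)$ and of $((x^0)^{p^{-N}})^\sharp$. Let $\Gamma'\subset\Gamma$ be an open subgroup which fixes $F'$ and stabilizes $B_0$.

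For $\xi\in B_0$ put
\[ S(\xi)=p^{-N-3}\bigl(\ell(\xi)-\ell(x^0)\bigr)\in(p\cO)^r . \]
The map $S$ is $\Gamma'$-equivariant, and $S(x)$ is mobile. For $i\in I_0$ we have
\[ (\xi^{\rho_{i,n}})^\sharp=u_{i,n}\exp\bigl(p^2\rho'_{i,n}\cdot S(\xi)\bigr), \]
where $u_{i,n}=((x^0)^{\rho_{i,n}})^\sharp\in U\cap F'$ and $\rho'_{i,n}=p^{N+1}\rho_{i,n}\in p\Z_p^r$. The series $\exp(p^2Y)$ has coefficients in $\Z_p$. We append the $u_{i,n}-1$ and the entries of the $\rho'_{i,n}$ to $w_n$, and enlarge $X$ accordingly. We may then eliminate the variables $T_i$, $i\in I_0$, in favour of $S$. The tuples $w_n$ now have entries in $\fm\cap F'$, as in \ref{par:bn}.

\subsection{}
For $i\in I_j$ with $j\geq1$, put $t_{i,n}(\xi)=(\xi^{\rho_{i,n}})^\sharp-1$. By \eqref{eq:scale},
\begin{equation}\label{eq:t}
\begin{split}
v(t_{i,n}(\xi))&\geq\min\{1,\ \delta_{j,n}v(\xi-1)\},\\
v(t_{i,n}(\xi)-t_{i,n}(x))&\geq\min\{1,\ \delta_{j,n}v(\xi-x)\}.
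\end{split}
\end{equation}
The element $\xi^{\rho_{i,n}}-1$ lifts $t_{i,n}(\xi)\bmod p$. Hence
\begin{equation}\label{eq:tlimit}
[t_{i,n}(\xi)]_{\delta_j}=\xi^{\lambda_i}-1 .
\end{equation}

For $0\leq j\leq e$, let $R_j$ be the ring of power series over $W(D)$ in $X$, $S$ and the $T_i$ with $i\in I_1\cup\dots\cup I_j$. For $b\in R_j^m$ put
\[ b_n(\sigma,\xi)=\sum_l\sigma(c_l)\,b_l\bigl(y_n;w_n,S(\xi),t_n(\xi)\bigr)\qquad(\sigma\in\Gamma',\ \xi\in B_0). \]
Then
\begin{equation}\label{eq:equiv}
b_n(\sigma,\sigma x)=\sigma\bigl(b_n(1,x)\bigr).
\end{equation}
Call $b$ \emph{null} if $b_n$ vanishes on $\Gamma'\times B_0$ for almost all $n$. Call $b$ \emph{$j$-stable} if there is a neighbourhood $\Omega$ of $(1,x)$ such that, for almost all $n$, we have $b_n(1,x)\neq0$ and
\[ v\bigl(b_n(\sigma,\xi)-b_n(1,x)\bigr)\geq v\bigl(b_n(1,x)\bigr)+\delta_{j,n}\qquad\text{on }\Omega. \]
In the second case $b_n$ has no zero on $\Omega$. On $B_0$ we have $\varphi_n=b_n(1,\cdot)$ for some $b\in R_e^m$. So Theorem~\ref{thm:nonvanishing} follows from the next proposition.

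\begin{prop}
Every element of $R_j^m$ is null or $j$-stable.
\end{prop}

\begin{proof}
We use induction on $j$. The case $j=0$ is Proposition~\ref{prop:charzero} with $S^0=S(x)$.

Let $j\geq1$, and let $b\in R_j^m$ be non-null. Expand $b=\sum_\nu b^{(\nu)}T^\nu$ in the variables indexed by $I_j$, with $b^{(\nu)}\in R_{j-1}^m$. By Lemma~\ref{lem:finite} there are a finite set $\Sigma$ of indices and identities
\begin{equation}\label{eq:comb}
b^{(\mu)}=\sum_{\nu\in\Sigma}a_{\mu\nu}b^{(\nu)}\qquad\text{for all }\mu,
\end{equation}
where the $a_{\mu\nu}$ are power series over one ring $W(D[1/h])$ in the variables of $R_{j-1}$. For almost all $n$ we have $y_n(h)\neq0$, so all these identities can be evaluated at $y_n$.

\emph{Step 1: the coefficients are nearly constant.}
Some $b^{(\nu)}$ with $\nu\in\Sigma$ is non-null, and each such element is $(j-1)$-stable. Choose $\nu_0\in\Sigma$ such that, for almost all $n$, the number $\beta_n=b^{(\nu_0)}_n(1,x)$ has least valuation among the $b^{(\nu)}_n(1,x)$, $\nu\in\Sigma$. Then $\beta_n\neq0$.

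Let $\Omega$ be a neighbourhood of $(1,x)$ on which $v(\xi-x)\geq1$ and on which the stability inequalities hold for all non-null $b^{(\nu)}$ with $\nu\in\Sigma$. By \eqref{eq:t}, the arguments of $a_{\mu\nu}$ at $\xi$ and at $x$ differ by elements of valuation at least $\delta_{j-1,n}$. So \eqref{eq:comb} shows that, for almost all $n$, the inequalities
\begin{equation}\label{eq:coeff}
v\bigl(b^{(\mu)}_n(1,x)\bigr)\geq v(\beta_n),\qquad
v\bigl(b^{(\mu)}_n(\sigma,\xi)-b^{(\mu)}_n(1,x)\bigr)\geq v(\beta_n)+\delta_{j-1,n}
\end{equation}
hold on $\Omega$ for all $\mu$ simultaneously.

\emph{Step 2: the limit series.}
Define power series over $(C^\flat)^{*\circ}$ by
\[ G_0(T)=\sum_\mu\bigl[b^{(\mu)}_n(1,x)/\beta_n\bigr]_{\delta_j}T^\mu,\qquad
G(Y)=G_0\bigl(((1+Y)^{\lambda_i}-1)_{i\in I_j}\bigr), \]
where $Y=(Y_1,\dots,Y_r)$. The coefficient of $T^{\nu_0}$ in $G_0$ is $1$. The $\lambda_i$ are linearly independent. By the elementary divisor theorem, the substitution defining $G$ therefore has the form $T_i\mapsto Y_i^{p^{e_i}}$, up to automorphisms of the two formal tori. Hence $G\neq0$.

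We claim that
\begin{equation}\label{eq:G}
\bigl[b_n(\sigma,\xi)/\beta_n\bigr]_{\delta_j}=G(\xi-1)\qquad\text{for }(\sigma,\xi)\in\Omega .
\end{equation}
Since $\delta_{j-1,n}/\delta_{j,n}\to\infty$, equations \eqref{eq:coeff} and \eqref{eq:vlimit} show that $[b^{(\mu)}_n(\sigma,\xi)/\beta_n]_{\delta_j}$ is the $\mu$th coefficient of $G_0$. Together with \eqref{eq:tlimit}, this proves \eqref{eq:G} for the sum of the terms with $|\mu|<M$, for any $M$. By \eqref{eq:t}, the remaining terms contribute an element of valuation at least $Mv(\xi-1)$ to each side. Letting $M\to\infty$ proves the claim.

\emph{Step 3: non-vanishing at $x$.}
If $\sigma$ is close to $1$, then $(\sigma,\sigma x)\in\Omega$. Equations \eqref{eq:equiv}, \eqref{eq:G} and \eqref{eq:vlimit} then give
\[ v\bigl(G(\sigma x-1)\bigr)=v\bigl(G(x-1)\bigr). \]
The point $x-1$ is mobile, so Lemma~\ref{lem:dominant} shows that $G(x-1)\neq0$. Thus there is a constant $\kappa$ such that
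\[ v(b_n(1,x))\leq v(\beta_n)+\kappa\delta_{j,n}\qquad\text{for almost all }n. \]

Shrink $\Omega$ so that $v(\xi-x)\geq\kappa+1$ on it. For almost all $n$ we have $(\kappa+1)\delta_{j,n}\leq\delta_{j-1,n}\leq1$. Then \eqref{eq:t} and \eqref{eq:coeff} give
\[ v\bigl(b_n(\sigma,\xi)-b_n(1,x)\bigr)\geq v(\beta_n)+(\kappa+1)\delta_{j,n}\qquad\text{on }\Omega. \]
Therefore $b$ is $j$-stable.
\end{proof}

\section{Serre--Tate parameters of a degenerating abelian variety}\label{sec:ST}

\subsection{}\label{par:unif}
We recall what we need from the theory of degenerations \cite{BL}, \cite[Chapters II--V]{FC}.

For $0\leq t\leq g$, let $\Xi=\Xi_t$ be the moduli scheme over $W$ of principally polarized $1$-motives $[\iota:\Z^t\to E]$. Here $E$ is an extension by $\Gm^t$ of a principally polarized abelian scheme of dimension $g-t$, on which we fix a level structure of some level $\geq3$ prime to $p$. The scheme $\Xi$ is a torsor over the $t$th power of the universal abelian scheme, under the torus of symmetric $t\times t$ matrices with entries in $\Gm$. It is smooth of relative dimension $d$. Let $\omega$ be the determinant of the cotangent space of $E$.

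Let $z\in\Xi(\cO)$ correspond to $M_z=[\iota:\Z^t\to E]$. Let $\tau$ be a positive definite symmetric matrix over $\Q$, and view $p^\tau=(p^{\tau_{ij}})$ as a homomorphism $\Z^t\to\Gm^t(C)$. The analytic quotient of $E_C$ by the lattice $(p^\tau\iota)(\Z^t)$ is a principally polarized abelian variety $A(z,\tau)$. The following facts are standard.
\begin{enumerate}
\item[(a)] Every point of $\cA_g(C)$ has the form $A(z,\tau)$, and its reduction is $E_k$. A homomorphism between two such abelian varieties lifts uniquely to a homomorphism $E\to E'$ over $\cO$ respecting the lattices. This is compatible with duality.
\item[(b)] For fixed $\tau$, the map $z\mapsto A(z,\tau)$ is an \'etale analytic map to the moduli stack. In particular $\Xi(\cO)\to\cA_g(C)$ is continuous and open.
\item[(c)] A Siegel modular form $\Phi$ over $\Z$, holomorphic at the cusp if $g=1$, has a Fourier--Jacobi expansion
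\[ \Phi(A(z,\tau))=\sum_\chi\Phi_\chi(z)\,p^{\operatorname{tr}(\chi\tau)}. \]
Here $\chi$ runs over the positive semidefinite half-integral matrices, and the $\Phi_\chi$ are sections over $\Xi$ of a power of $\omega$.
\item[(d)] There are finitely many tuples $(\epsilon_1,\dots,\epsilon_a)$ of positive semidefinite integral symmetric matrices with positive definite sum, such that every $\tau$ is $\GL_t(\Z)$-equivalent to $\sum\tau_i\epsilon_i$ for one of these tuples, with all $\tau_i\in\Q_{>0}$.
\end{enumerate}
For $\tau=\sum\tau_i\epsilon_i$, the sum in (c) is the value at $X_i=p^{\tau_i}$ of
\begin{equation}\label{eq:FJ}
\sum_\chi\Phi_\chi(z)\prod_iX_i^{\operatorname{tr}(\chi\epsilon_i)} .
\end{equation}
This is a power series in $X$: each monomial comes from finitely many $\chi$, because $\sum\epsilon_i$ is positive definite.

\subsection{}\label{par:ST}
The Serre--Tate theorem holds for $1$-motives \cite{BM}. Over artinian local $W$-algebras with residue field $k$, deforming a $1$-motive is equivalent to deforming its $p$-divisible group. This applies to points and homomorphisms over $\cO$, since each $\cO/p^N$ is a filtered union of such algebras.

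Suppose that $y\in\Xi(k)$ has ordinary abelian part. Then $M_y[p^\infty]\cong\mu_{p^\infty}^g\times(\Q_p/\Z_p)^g$. As in \cite[\S2]{Ka}, a deformation of $M_y$ over $\cO$ is classified by a bilinear pairing $q$, with values in $U$, between the \'etale Tate modules of $M_y$ and of its dual. A homomorphism $\phi$ between deformations satisfies
\begin{equation}\label{eq:q}
q'(\phi a,b)=q(a,\phi^\vee b).
\end{equation}
The principal polarization lifts exactly when $q$ is symmetric. So a basis of the \'etale Tate module identifies the residue polydisc of $y$ in $\Xi(\cO)$ with $U^d$, by $z\mapsto(q_{ij}(z))_{i\leq j}$.

\begin{defn}
For $A=A(z,\tau)\in\cU$, let $\Per(A)$ be the $\Q_p$-span of the numbers $\log q_{ij}(z)$.
\end{defn}

\begin{lem}\label{lem:isogeny}
A homomorphism $A(z,\tau)\to A(z',\tau')$ functorially induces a homomorphism $M_z\to M_{z'}$ over $\cO$. The space $\Per(A)$ depends only on the isogeny class of $A\in\cU$.
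\end{lem}

\begin{proof}
The abelian quotient of $E$ is proper, and $C^\times=\cO^\times\times p^\Q$. Hence $E(C)=E(\cO)\times(p^\Q)^t$. A homomorphism $E\to E'$ is given by monomials on the tori, so it respects this decomposition. By \ref{par:unif}(a), we have such a homomorphism which is compatible with $p^\tau\iota$ and $p^{\tau'}\iota'$. It is therefore compatible with $\iota$ and $\iota'$.

An isogeny has an inverse up to an integer multiple. So the maps $\phi$ and $\phi^\vee$ in \eqref{eq:q} are isomorphisms after tensoring with $\Q_p$. Taking logarithms shows that the two spans agree.
\end{proof}

\subsection{}\label{par:family}
We now put a sequence of residue polydiscs into one family. Let $Y_0\subset\Xi_k$ be locally closed, and let $y_n\in Y_0(k)$. Cover $Y_0$ by finitely many affine open subschemes of $\Xi$ in which $Y_0$ is closed, on which $\omega$ is trivial, and which have \'etale coordinates. One of them, say $\Xi'$ with coordinates $x_1,\dots,x_d$, contains almost all the $y_n$.

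The functions on $\Xi'_k$ which vanish at almost all $y_n$ form a prime ideal. It is finitely generated, so it defines an integral subscheme $Y\subset Y_0$ containing almost all $y_n$. Let $D$ be the integral closure of $k[Y]$ in an algebraic closure of $k(Y)$. Then $D$ is a perfect domain, and $\Spec D$ has no nontrivial connected finite \'etale cover. Extend each $y_n\in Y(k)$ to a homomorphism $D\to k$. Every nonzero element of $D$ divides a nonzero element of $k[Y]$, so this sequence is generic.

Let $\bar x_i\in D$ be the image of $x_i$. By \'etaleness, the assignment $x_i\mapsto[\bar x_i]+T_i'$ defines a morphism
\[ \Spf W(D)[[T_1',\dots,T_d']]\to\Xi' . \]
For each $k$-homomorphism $y:D\to k$, it identifies $\Spf W[[T']]$ with the completion of $\Xi$ at the image of $y$. Pulling back \eqref{eq:FJ} gives an element of $W(D)[[X,T']]$.

We will need to change coordinates. Suppose that $T_1,\dots,T_d\in(p,T')$ specialize at every $y$ to a system of coordinates on $\Spf W[[T']]$. Their Jacobian determinant modulo $(p,T')$ then lies in no maximal ideal of $D$, since all maximal ideals have residue field $k$. Hence
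\begin{equation}\label{eq:coords}
W(D)[[T']]=W(D)[[T]].
\end{equation}

\begin{lem}\label{lem:STfamily}
Suppose that $Y_0$ is the ordinary locus. There are coordinates $T$ as in \eqref{eq:coords} such that the $1+T_i$ specialize at every $y$ to the Serre--Tate parameters $q_{ij}$ for some basis.
\end{lem}

\begin{proof}
Let $\cG$ be the $p$-divisible group of the $1$-motive over $R=W(D)[[T']]/(p,T')^N$. It is an extension of an \'etale group by a multiplicative group. Over $D$ both are constant, and the extension splits uniquely because $D$ is perfect. Fix a basis of the \'etale Tate module, and use the polarization to trivialize the multiplicative part.

We use the construction of \cite[\S\S1--2]{Ka}. The splitting attaches to the $i$th basis vector a point of $\cG[p^M](D)$. Lift it to $\cG(R)$ and multiply by $p^M$. For large $M$ the result does not depend on the choices. It lies in
\[ \ker\bigl(\cG(R)\to\cG(D)\bigr)=\bigl(1+(p,T')R\bigr)^g . \]
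Letting $N\to\infty$, we obtain elements $q_{ij}\in1+(p,T')$. The construction commutes with base change, so they specialize at each $y$ to the Serre--Tate parameters. Let $T$ consist of the $q_{ij}-1$ with $i\leq j$, and apply \ref{par:ST} and \eqref{eq:coords}.
\end{proof}

\section{Isogenies of arbitrary degree}\label{sec:proof}

\subsection{}\label{par:equations}
The subvariety $Z$ is the common zero locus of finitely many Siegel modular forms over $C$. Each of them is a $C$-linear combination of forms over $\Z$ of the same weight. So there are $c_1,\dots,c_m\in C$ such that each equation of $Z$ has the form $\sum c_l\Phi_l$, with the $\Phi_l$ defined over $\Z$. We define mobile points and test points using these $c_l$.

\subsection{Proof of Theorem~\ref{thm:periods}}
Let $\mathcal B\subset C^r$ be the set in the theorem. By Lemma~\ref{lem:dense}, the images under $\ell$ of the test points are dense in $C^r$. It therefore suffices to show that $\ell(x)$ is not in the closure of $\mathcal B$ when $x$ is a test point.

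Suppose that $s_n\to\ell(x)$, where the coordinates of $s_n$ span $\Per(A_n)$ and $A_n\in Z(C)\cap\cU$. Write $A_n=A(z_n,\tau_n)$. By \ref{par:unif}(d) we may assume that $t$ and the tuple $(\epsilon_i)$ are the same for almost all $n$, with $\tau_n=\sum\tau_{i,n}\epsilon_i$. Apply \ref{par:family} and Lemma~\ref{lem:STfamily} to the reductions $y_n$ of the $z_n$. Let $u_n\in U^d$ be the resulting vector of Serre--Tate parameters of $z_n$.

The vectors $\log u_n$ and $s_n$ define surjections from $\Q_p^d$ and $\Q_p^r$ onto $\Per(A_n)$. Since $r\leq d$, the first factors through the second by a surjection $\Q_p^d\to\Q_p^r$. In other words, $\log u_n=\gamma_ns_n$ for a $d\times r$ matrix $\gamma_n$ of rank $r$. Since $\ell$ is open, there are $x_n\to x$ with $\ell(x_n)=s_n$. The kernel of $\log$ on $U$ is $\mu_{p^\infty}$, so
\[ u_n=\zeta_n\,(x_n^{\gamma_n})^\sharp,\qquad\zeta_n\in\mu_{p^\infty}^d . \]

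For $\xi\in\tU^r$, let $z_n(\xi)$ be the lift of $y_n$ with Serre--Tate parameters $\zeta_n(\xi^{\gamma_n})^\sharp$. Put $A_n(\xi)=A(z_n(\xi),\tau_n)$. Consider one equation $\sum c_l\Phi_l$ of $Z$. In the expansion of each $\Phi_l$ in $W(D)[[X,T]]$, replace $1+T_i$ by $(1+X_i')(1+T_i)$, where the $X_i'$ are new variables. The value of the equation at $A_n(\xi)$ is then a function $\varphi_n(\xi)$ as in \ref{par:data}, with
\[ w_n=\bigl((p^{\tau_{i,n}})_i,\ \zeta_n-1\bigr). \]
The entries of $w_n$ lie in $\fm\cap F$, as required.

We have $\varphi_n(x_n)=0$ and $x_n\to x$. So the second alternative of Theorem~\ref{thm:nonvanishing} is impossible. Applying this to each equation, we find a neighbourhood $B$ of $x$ and an index $n$ with $A_n(B)\subset Z(C)$.

Since $\ell$ is open, the Serre--Tate parameters of the points $z_n(\xi)$, $\xi\in B$, include
\[ \zeta_n(x^{\gamma_n})^\sharp\exp(\gamma_ns) \]
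for all sufficiently small $s\in C^r$. These form an analytic submanifold of dimension $r$. By \ref{par:unif}(b) we get $\dim Z\geq r$, a contradiction.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
By \ref{par:unif}(a,b) and \ref{par:ST}, the set $\cU$ is covered by the images of continuous open maps $U^d\to\cU$, given by Serre--Tate parameters with $y$ and $\tau$ fixed. It suffices to show that the set in the theorem has nowhere dense preimage under each of these maps.

The set $\cU$ is stable under isogeny. By Lemma~\ref{lem:isogeny}, the preimage is therefore contained in $\log^{-1}(\mathcal B)$, where $\mathcal B$ is the set in Theorem~\ref{thm:periods} for $r=d$. This is nowhere dense, because $\log:U^d\to C^d$ is continuous and open.\qed

\section{Isogenies of degree prime to $p$}\label{sec:primetop}

\subsection{}\label{par:leaves}
In this section we prove Theorem~\ref{thm:primetop}. No direction is expanded, so Proposition~\ref{prop:charzero} takes the place of Theorem~\ref{thm:nonvanishing}. We use three standard facts about a $p$-divisible group $\cG_0$ over $k$.
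\begin{enumerate}
\item[(a)] In a family of $p$-divisible groups over a $k$-variety, the locus where the geometric fibre is isomorphic to $\cG_0$ is locally closed. The family becomes constant on a profinite \'etale cover of the perfection of this locus. See \cite[\S\S1--2]{Oo} and \cite[\S4.3]{CS}.
\item[(b)] A deformation of $\cG_0\otimes_kD$ over a nilpotent thickening of $D$ is pulled back from the universal deformation of $\cG_0$. The condition that a given homomorphism lifts is closed. This follows from \cite[Proposition 2.9 and Theorem 2.16]{RZ}.
\item[(c)] The compact group $\operatorname{Aut}(\cG_0)$ acts continuously on the $\cO$-points of the universal deformation space. Indeed, by \cite[Lemma 1.1.3]{Ka}, an automorphism close to $1$ acts trivially modulo a high power of the maximal ideal.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:primetop}}
Fix $t$, $\tau$ and any point $y\in\Xi_t(k)$. Let $\cG_0=M_y[p^\infty]$, with principal quasi-polarization $\psi_0$. By \ref{par:ST}, the completion $\Spf W[[T_1,\dots,T_d]]$ of $\Xi$ at $y$ is the locus in the deformation space of $\cG_0$ where $\psi_0$ lifts. We use $T$ to identify the residue polydisc of $y$ with $\fm^d$.

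Take $r=d$, and let $z\in\fm^d$ be mobile. By Lemma~\ref{lem:dense} and \ref{par:unif}(a,b), it suffices to rule out a sequence $z_n\to z$ such that each $A(z_n,\tau)$ lies in the prime-to-$p$ Hecke orbit of a point $A(z_n',\tau_n)\in Z(C)$. Suppose that there is such a sequence. As before, we may assume that $\tau_n=\sum\tau_{i,n}\epsilon_i$ for a fixed tuple $(\epsilon_i)$.

By Lemma~\ref{lem:isogeny} there are isomorphisms $M_{z_n}[p^\infty]\cong M_{z_n'}[p^\infty]$ which respect the quasi-polarizations up to $\Z_p^\times$. So the reductions $y_n$ of the $z_n'$ lie in the locus $Y_0$ of \ref{par:leaves}(a). Apply \ref{par:family} to this sequence, and choose an isomorphism of the $p$-divisible group over $D$ with $\cG_0\otimes_kD$.

The quasi-polarization over $D$ then comes from a quasi-polarization $\psi_1$ of $\cG_0$, because homomorphisms of $p$-divisible groups do not change under extensions of algebraically closed fields. Our isomorphisms reduce to elements $\phi_n\in\operatorname{Aut}(\cG_0)$ with $\phi_n^*\psi_1\in\Z_p^\times\psi_0$. By compactness the $\phi_n$ have a limit. Changing the trivialization over $D$ by this limit, we may assume that $\phi_n\to1$ and $\psi_1\in\Z_p^\times\psi_0$.

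By \ref{par:leaves}(b) we obtain a homomorphism $W[[T]]\to W(D)[[T']]$. By \ref{par:ST} it specializes to an isomorphism at each point $D\to k$, so \eqref{eq:coords} holds. In the coordinates $T$ on the residue polydisc of $y_n$, the point $z_n'$ is $\phi_nz_n$. This tends to $z$ by \ref{par:leaves}(c).

Let $\sum c_l\Phi_l$ be a nonzero equation of $Z$. Let $b_l\in W(D)[[X,T]]$ be the expansion of $\Phi_l$, and put $w_n=(p^{\tau_{i,n}})_i$. In the notation of \ref{par:bn} we have $b_n(1,\phi_nz_n)=0$. This excludes case (ii) of Proposition~\ref{prop:charzero} at the point $z$. So case (i) holds, and by \ref{par:unif}(b) the modular form vanishes on a nonempty open subset of $\cA_g(C)$. This is impossible, since $\cA_g$ is irreducible.\qed

\begin{thebibliography}{Fu2}

\bibitem[BM]{BM} A. Bertapelle and N. Mazzari, \emph{On deformations of $1$-motives}, Canad. Math. Bull. \textbf{62} (2019).

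\bibitem[BL]{BL} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology \textbf{30} (1991).

\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[CO]{CO} C.-L. Chai and F. Oort, \emph{Abelian varieties isogenous to a Jacobian}, Ann. of Math. \textbf{176} (2012).

\bibitem[DD]{DD} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. \textbf{128} (1988).

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fu1]{Fu1} Y. Fu, \emph{A rigid analytic curve can have a dense $p$-adic orbit}, arXiv:2610.12759.

\bibitem[Fu2]{Fu2} Y. Fu, \emph{Hecke orbits on globally Drinfeld-uniformized Shimura varieties are $p$-adically nowhere dense}, arXiv:2610.28869.

\bibitem[Ka]{Ka} N. Katz, \emph{Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981.

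\bibitem[MZ]{MZ} D. Masser and U. Zannier, \emph{Abelian varieties isogenous to no Jacobian}, Ann. of Math. \textbf{191} (2020).

\bibitem[MP]{MP} D. Maulik and B. Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012).

\bibitem[Oo]{Oo} F. Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[Qi]{Qi} C. Qiu, \emph{The Manin--Mumford conjecture and the Tate--Voloch conjecture for a product of Siegel spaces}, Algebra Number Theory \textbf{17} (2023).

\bibitem[Ra]{Ra} J. Rabinoff, \emph{Higher-level canonical subgroups for $p$-divisible groups}, J. Inst. Math. Jussieu \textbf{11} (2012).

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies \textbf{141}, Princeton, 1996.

\bibitem[Sca]{Sca} T. Scanlon, \emph{$p$-adic distance from torsion points of semi-abelian varieties}, J. reine angew. Math. \textbf{499} (1998).

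\bibitem[Sch]{Sch} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem[Ts]{Ts} J. Tsimerman, \emph{The existence of an abelian variety over $\overline\Q$ isogenous to no Jacobian}, Ann. of Math. \textbf{176} (2012).

\bibitem[Xi]{Xi} J. Xie, \emph{Algebraic dynamics of the lifts of Frobenius}, Algebra Number Theory \textbf{12} (2018).

\end{thebibliography}

\end{document}
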